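\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\wt}{\widetilde}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\head}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title[Decay of correlations on every closed surface]{Polynomial decay of correlations for geodesic flows on the sphere and every other closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed surface, the sphere and the torus included, is shown to carry a smooth Riemannian metric whose geodesic flow has correlations $O(t^{-5})$ and satisfies the central limit theorem. More generally, we find the optimal mixing exponent for surfaces with focusing caps of finite order.
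\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that a geodesic flow can mix at a summable rate on any closed surface, whatever its topology. For a closed Riemannian surface $S$, let $g_t$ be the geodesic flow on $M=T^1S$, let $\mu$ be the Liouville probability measure, and put
$$
\rho_{\phi,\psi}(t)=\int_M\phi\,(\psi\circ g_t)\,d\mu-\int_M\phi\,d\mu\int_M\psi\,d\mu .
$$

\begin{theorem}\label{thm:main}
Every closed connected surface has a $C^\infty$ Riemannian metric such that, for some $k$ and all $\phi,\psi\in C^k(M)$,
$$
|\rho_{\phi,\psi}(t)|\le C(\phi,\psi)\,t^{-5}\quad\text{for all }t>0.
$$
For this metric the exponent $5$ cannot be increased, and all H\"older observables satisfy the central limit theorem.
\end{theorem}

The metrics are of the kind introduced by Donnay. They are negatively curved outside finitely many positively curved, rotationally symmetric caps. Each cap is bounded by a closed geodesic, its \emph{neck}. We speak of a \emph{capped surface of order $r$} when the curvature vanishes to order $r-2$ on the most degenerate neck; see Section~\ref{ss:capped}. Theorem~\ref{thm:main} comes from the case $r=3$ of the next result, where $\partial_t$ denotes differentiation along the flow.

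\begin{theorem}\label{thm:caps}
Let $S$ be a capped surface of order $r\in(2,\infty)$. Let $a=\frac{r+2}{r-2}$ and $\eta\in(0,1]$.
\begin{enumerate}[{\rm(1)}]
\item There is $k_0$ such that $|\rho_{\phi,\psi}(t)|\le C(\phi,\psi)t^{-a}$ for all $t>0$, whenever $\phi$ and $\partial_t^i\psi$, $0\le i\le k_0$, are $\eta$-H\"older.
\item There is a smooth $\phi$, supported away from the necks, such that $t^{a+\epsilon}\rho_{\phi,\phi}(t)$ is unbounded for every $\epsilon>0$.
\item If $\phi$ is $\eta$-H\"older with mean zero, then $n^{-1/2}\int_0^{nt}\phi\circ g_s\,ds$ converges weakly in $C[0,1]$ to a Brownian motion. Its variance is positive for all $\phi$ outside a proper closed subspace.
\end{enumerate}
\end{theorem}

\begin{remark}
Every closed surface has capped metrics of every order $r>2$, so every exponent $a>1$ occurs on the sphere. These metrics are $C^2$, and they are $C^\infty$ when the orders of the caps are odd integers. We do not know whether a $C^\infty$ metric on the sphere can mix faster than $t^{-5}$. Part (2) concerns the exponent only: no asymptotic formula is claimed.
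\end{remark}

In negative curvature, the central limit theorem goes back to Sinai and Ratner \cite{Ra}, and exponential mixing is due to Dolgopyat \cite{Dol} and Liverani \cite{Li}. These results say nothing about the sphere or the torus, which carry no Anosov geodesic flow. Ergodic geodesic flows on the sphere were constructed by Donnay \cite{Don} and by Burns and Gerber \cite{BG}, who obtained real analytic Bernoulli examples. The construction has been extended to embedded surfaces \cite{BD}, to all three-manifolds \cite{KB}, and recently to all products of spheres \cite{BGR}. These results are qualitative. Weaver counted closed geodesics on surfaces with caps \cite{We}, and Pesin, Senti and Shahidi obtained polynomial mixing for area-preserving surface diffeomorphisms of finite smoothness \cite{PSS}. To our knowledge, neither a rate of mixing nor a central limit theorem was known for the Liouville measure of any geodesic flow on the sphere or the torus.

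Our starting point is an idea of Lima, Matheus and Melbourne \cite{LMM}. They proved the bound $t^{-a+\epsilon}$ for nonpositively curved surfaces with a neck of profile $1+|s|^r$, $r\ge4$; see also \cite{LMM2}. Instead of estimating the Riccati equation near the degenerate geodesic, they integrate the Clairaut relation. A whole passage through the neck then becomes one explicit shear, and hence one step of a uniformly hyperbolic map. The tail of the passage time is converted into a mixing rate by a theorem of B\'alint, Butterley and Melbourne \cite{BBM}. The computation of the shear does not depend on the sign of the curvature, and we apply it to the boundary of a cap.

The rest of the argument in \cite{LMM} uses the regularity of horocycle foliations in nonpositive curvature to verify the Chernov axioms. Our surfaces have conjugate points, and we proceed differently. We cut the negatively curved part into ideal triangles that spiral towards the necks, and record the moments when a geodesic changes from turning left to turning right. This imitates the coding of the modular surface by Series \cite{Se}. We show that it remains an exact Markov coding when the caps are attached. It has finitely many rectangles, and all but finitely many branches are Clairaut shears in suitable coordinates. This is why every $r>2$ is allowed and no $\epsilon$ is lost.

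\begin{remark}
The cone condition across a cap (Lemma~\ref{lem:twist}) is due to Donnay and to Burns and Gerber. The use of the contact form in Lemma~\ref{lem:eigen} follows \cite{Me,BBM}. The proof of optimality is a low-frequency version of operator renewal theory \cite{Sa02,MT}.
\end{remark}

Section~\ref{sec:surfaces} introduces the surfaces, and Section~\ref{sec:GM} states the abstract results that we use. Section~\ref{sec:trans} computes the transitions through a cap. The Poincar\'e section is built in Section~\ref{sec:section}, and the abstract hypotheses are checked in Section~\ref{sec:verify}. Section~\ref{sec:proofs} contains the proofs of the theorems.

We write $A\ll B$ if $A\le CB$ with a uniform constant $C$, and $A\approx B$ if $A\ll B\ll A$. The constant $\lambda\in(0,1)$ may increase from one statement to the next.

\section{Surfaces with focusing caps}\label{sec:surfaces}

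\subsection{Geodesic flows}

Let $K$ be the curvature and $\alpha$ the contact form on $M$. If $f(z)=g_{\tau(z)}z$ is a Poincar\'e map between two sections, the first variation formula gives
\begin{equation}\label{eq:contact}
f^*\alpha=\alpha+d\tau .
\end{equation}
Thus $f$ preserves the area $|d\alpha|$. A vector tangent to a section is a variation of geodesics. It is determined by its normal component $j$, which solves $j''+Kj=0$.

\head{The form $Q$} Put $Q=jj'$. Along an orbit,
\begin{equation}\label{eq:Q}
Q'=(j')^2-Kj^2 .
\end{equation}

Consider the unit vectors that cross a given curve from a given side. Let $x$ be arclength on the curve, and let $\vartheta$ be the angle between the vector and a parallel field along the curve. With suitable orientations, $j=\sin\omega\,\delta x$ and $j'=\delta\vartheta$, where $\omega\in(0,\pi)$ is the crossing angle. Hence
\begin{equation}\label{eq:coord}
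Q=\sin\omega\,\delta x\,\delta\vartheta .
\end{equation}
If the curve is a geodesic and $c$ is the tangential component of the vector, this reads $Q=\delta x\,\delta c$.

\subsection{Surfaces of revolution}

The metric $ds^2+\xi(s)^2d\theta^2$, $\theta\in\R/\ell\Z$, has curvature $K=-\xi''/\xi$. Along a unit speed geodesic the \emph{Clairaut constant} $c=\xi^2\dot\theta$ does not change, and
\begin{equation}\label{eq:Clairaut}
\dot s^2=1-c^2/\xi^2 .
\end{equation}
We use $(\theta,c)$ as coordinates for the vectors that cross a parallel from a given side. In these coordinates $\alpha=c\,d\theta$.

\subsection{Capped surfaces}\label{ss:capped}

Write $u^{[r]}=\operatorname{sgn}(u)|u|^r$.

\head{Capped surface} This is a closed connected Riemannian surface with a nonempty finite family of disjoint closed discs, the \emph{caps}, such that:
\begin{enumerate}[(C1)]
\item The metric is smooth off the boundaries of the caps, the \emph{necks}, and $K<0$ outside the caps.
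\item A neighborhood of each cap is a surface of revolution. On the cap, $K$ is a nonincreasing function of the distance to the pole.
\item Near the $i$th neck $\{u=0\}$, with the cap on the side $u<0$, the metric is
$$
\xi^4A(u)^2du^2+\xi^2d\theta^2,\qquad \xi^{-2}=1-u^{[r_i]},
$$
where $r_i>2$ and $A$ is smooth and positive.
\end{enumerate}
The \emph{order} of the surface is $r=\max r_i$. We put $\beta=\frac{2r}{r-2}=a+1$, so $\beta>2$.

\medskip
Suppose that a smooth metric satisfies (C1) and (C2), and that its necks are geodesic parallels on which $K$ changes sign with a zero of finite order. Then (C3) holds with $r_i$ odd: normalize $\xi=1$ on the neck and take $u=(1-\xi^{-2})^{1/r_i}$.

In (C3) we have $d\xi/ds=\frac{r_i}2|u|^{r_i-1}\xi/A$, so the neck is a geodesic. Differentiating again,
\begin{equation}\label{eq:K}
K=-u^{[r_i-2]}\kappa(u),\quad\text{with $\kappa$ positive and $C^1$ near $0$.}
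\end{equation}
By (C2), $K>0$ inside the cap. Hence $\xi$ increases from $0$ to $1$ between the pole and the neck, with $\xi'>0$ in the open cap.

\begin{lemma}\label{lem:exist}
For each $r>2$, every closed connected surface has a capped metric with all $r_i=r$. It is $C^\infty$ if $r$ is an odd integer.
\end{lemma}

\begin{proof}
This is Donnay's construction. Start from (C3) with $A=1$ and $|u|$ small, where $K$ is decreasing by \eqref{eq:K}. Extend $K(s)$ inwards as a smooth monotone function that quickly becomes constant, and solve $\xi''=-K\xi$. The solution reaches zero and is a multiple of a sine near that point. One choice of $\ell$ therefore gives a smooth pole.

Remove three points from the given surface and take a hyperbolic metric with three cusps. Cut each cusp along a horocycle, where the circumference and its derivative are both equal to some $L_1>0$. Just outside the neck, the circumference $L(s)=\ell\xi(s)$ satisfies $L''>0$ and $0<L'<L_1$. After rescaling the cap, also $L<L_1$. The two germs can then be joined, over an interval of suitable length, by a smooth function with $L''>0$.
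\end{proof}

\subsection{The negatively curved part}\label{ss:X}

Let $S_0$ be the closure of the complement of the caps. Its double is a closed surface with a $C^2$ metric whose curvature is negative off the necks. The universal cover $X$ of the double is a CAT(0) plane with no flat strips, and it is quasi-isometric to the hyperbolic plane. We use the following standard consequences \cite{BH}.
\begin{enumerate}[$\circ$]
\item The circle $\partial X$ is equivariantly homeomorphic to the boundary for any hyperbolic metric on the double.
\item Two distinct points of $\partial X$ are joined by a unique geodesic, which depends continuously on them.
\item The distance to a geodesic is convex along any other geodesic, and it tends to zero at a common endpoint.
\end{enumerate}
We write $z^\pm\in\partial X$ for the forward and backward endpoints of $z\in T^1X$.

Fix a lift $\wt S_0\subset X$, with deck group $\Gamma=\pi_1(S_0)$. It is convex and is bounded by lifts of the necks, called \emph{boundary lines}. Orient each neck by $\theta$. The endpoints $B^\pm$ of a boundary line $B$ split $\partial X$ into two open arcs: the \emph{front arc}, on the side of $\wt S_0$, and the \emph{back arc}.

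\section{Gibbs--Markov flows and polynomial mixing}\label{sec:GM}

Let $\A$ be a countable set and let $F$ be the shift on $Y=\A^\Z$. Write $U_n=\sum_{i<n}U\circ F^i$ and $N(y,\bar y)=\min\{|n|:y_n\ne\bar y_n\}$. Lipschitz continuity refers to the metric $\lambda^N$. A function $U$ is \emph{locally H\"older} if $|U(y)-U(\bar y)|\ll\lambda^{N(y,\bar y)}$ whenever $y_0=\bar y_0$. It is \emph{one-sided} if it depends only on the future $(y_n)_{n\ge0}$.

\head{Sinai's lemma} Let $y^\circ$ be obtained from $y$ by replacing the negative coordinates by a fixed symbol. If $U$ is locally H\"older, then
\begin{equation}\label{eq:Sinai}
\chi_U(y)=\sum_{n\ge0}\bigl[U(F^ny)-U(F^ny^\circ)\bigr]
\end{equation}
is bounded and locally H\"older, and $U+\chi_U\circ F-\chi_U$ is one-sided.

\head{Gibbs measures} Let $U$ be one-sided and locally H\"older, with $\sum_{\sa\in\A}\sup_{[\sa]}e^{-U}<\infty$. By \cite{Sa03} there are $P\in\R$ and an ergodic invariant probability measure $\nu$ such that
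$$
\nu[y_0\dots y_{n-1}]\approx e^{-U_n(y)-nP}.
$$
The one-sided shift is then a full branch Gibbs--Markov map, meaning that the logarithm of its Jacobian is locally H\"older. In particular, conditional expectation on the future maps Lipschitz functions boundedly to Lipschitz functions. The transfer operator $\cL$ has a spectral gap on one-sided Lipschitz functions, and the coordinates are exponentially $\psi$-mixing \cite{AD}.

\head{Approximate eigenfunctions} A one-sided function $\varphi$ has \emph{approximate eigenfunctions} on a finite set $\A_0\subset\A$ if the following holds for arbitrarily large $\kappa_1,\kappa_2$. There is a sequence of real numbers $b$ with $|b|\to\infty$, and for each $b$ there are $\omega\in\R$ and a one-sided function $h$ of modulus one and Lipschitz constant $O(|b|)$, such that
\begin{equation}\label{eq:approx}
\bigl|e^{ib\varphi_n}\,h\circ F^n-e^{i\omega}h\bigr|\ll|b|^{-\kappa_2}\ \text{ on }\A_0^\Z,\qquad n=\lfloor\kappa_1\log|b|\rfloor .
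\end{equation}

Let $Y^\varphi$ be the suspension with roof $\varphi$. Call $v:Y^\varphi\to\R$ \emph{admissible} if it is bounded and $|v(y,u)-v(\bar y,u)|\ll\varphi(y)\lambda^{N(y,\bar y)}$. We use the following case of \cite[Theorem~3.2]{BBM}.

\begin{theorem}[B\'alint, Butterley \& Melbourne]\label{thm:BBM}
Let $\nu$ be a Gibbs measure. Let $\varphi\ge1$ be one-sided and locally H\"older, with $\nu(\varphi>t)\ll t^{-\beta}$ for some $\beta>1$. Suppose that $\varphi$ has no approximate eigenfunctions on some finite set $\A_0$. Then there is $k_0$ with the following property. If $v$ is admissible and H\"older in $u$, and $\partial_t^iw$ is admissible for $0\le i\le k_0$, then the correlation of $v$ and $w$ under the suspension flow is $O(t^{-(\beta-1)})$.
\end{theorem}

\section{Dynamics of transitions in the caps}\label{sec:trans}

In this section we fix one cap, and $r,\beta$ refer to that cap.

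\subsection{Crossing a cap}

\begin{lemma}\label{lem:twist}
There is a smooth nondecreasing function $\zeta_0:(-1,1)\to\R$ such that a geodesic entering the cap at $(\theta,c)$ leaves it at $(\theta+\zeta_0(c),c)$. In particular, $Q$ is at least as large at the exit as at the entrance.
\end{lemma}

\begin{proof}
By \eqref{eq:Clairaut} the geodesic descends to $\xi=|c|$ and returns. Its angular displacement modulo $\ell$ and its travel time are smooth in $c$. Indeed, the metric is smooth off the neck, and near the neck both quantities are integrals with integrands smooth in $c$. Let $\zeta_0$ be a continuous lift of the displacement. Since $\zeta_0'$ is even, it suffices to consider $c>0$.

Integrating $\xi''=-K\xi$ gives $(\xi')^2=(1-\xi^2)\overline K(\xi)$, where $\overline K(\xi)$ is the mean of $K$ over $[\xi,1]$ with respect to $\xi\,d\xi$. By (C2), $\overline K$ is nonincreasing. Up to an additive constant,
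$$
\zeta_0(c)=2\int_c^1\frac{c\,\overline K(\xi)^{-1/2}\,d\xi}{\xi\sqrt{(\xi^2-c^2)(1-\xi^2)}}
=2\int_0^{\pi/2}\overline K(\xi(c,\omega))^{-1/2}\,d\omega,
$$
where $\xi(c,\omega)^{-2}=\sin^2\omega+c^{-2}\cos^2\omega$. The last integrand is nondecreasing in $c$. Finally, $Q=\delta\theta\,\delta c$ on the neck, so $Q$ increases by $\zeta_0'(c)(\delta c)^2$.
\end{proof}

\subsection{The transition map $f_0$ and its derivatives}

Fix a small $u_0>0$. Consider a geodesic that crosses the parallel $u=u_0$ towards the cap, and suppose that $e=c^{-2}-1$ is small and nonzero. By (C3) and \eqref{eq:Clairaut},
$$
|d\theta/du|=A(u)\,(e+u^{[r]})^{-1/2}.
$$
The geodesic turns at the point $u_*$ given by $u_*^{[r]}=-e$. This point is outside the cap if $e<0$ and inside if $e>0$. After a time $T(c)$ the geodesic is back on $u=u_0$.

\head{Transition map $f_0$} The resulting map is the shear $f_0(\theta,c)=(\theta+\zeta(c),c)$, where
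$$
\zeta(c)=2\operatorname{sgn}(c)\int_{u_*}^{u_0}\frac{A(u)\,du}{\sqrt{e+u^{[r]}}}.
$$

\begin{lemma}\label{lem:shear}
For small $e\ne0$ the following hold.
\begin{enumerate}[{\rm(1)}]
\item $T\approx|\zeta|\approx|e|^{-1/\beta}$, \ $|\zeta'|\approx|\zeta|^{\beta+1}$, \ $|\zeta''|\ll|\zeta'|^2$, \ and $T'=c\,\zeta'$.
\item There is a constant $d$ such that $\|Dg_t\|\ll T^d$ at the entry vector, for $0\le t\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume $c>0$. Put $\epsilon=|e|^{1/r}$ and $\pm=\operatorname{sgn}e$. Substituting $u=\epsilon x$ gives $\zeta=2|e|^{-1/\beta}G_A(\epsilon)$, where
$$
G_A(\epsilon)=\int_{\mp1}^{u_0/\epsilon}\frac{A(\epsilon x)\,dx}{\sqrt{x^{[r]}\pm1}}.
$$
Since $r>2$, dominated convergence gives $G_A(\epsilon)\to C_\pm A(0)$ with $0<C_\pm<\infty$. This holds for any smooth function in place of $A$. Moreover,
$$
\epsilon\,G_A'(\epsilon)=G_{uA'}(\epsilon)-\epsilon^{r/2-1}u_0A(u_0)(u_0^r+e)^{-1/2}.
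$$
Using this identity twice, we see that $\epsilon\partial_\epsilon G_A$ and $(\epsilon\partial_\epsilon)^2G_A$ tend to zero. Hence $|\partial_e^i\zeta|\approx|e|^{-1/\beta-i}$ for $i=0,1,2$. As $|de/dc|\approx1$, the estimates on $\zeta$ follow. Also $T\approx\zeta$ because $\dot\theta\approx1$, and $T'=c\zeta'$ is \eqref{eq:contact}.

(2) We claim that the time $t$ needed to reach the level $u$ satisfies $t\ll|u|^{1-r/2}$. If $u>0$, then $e\ge-u^r$, so $t\ll\int_u^\infty(x^r-u^r)^{-1/2}dx\ll u^{1-r/2}$. If $u<0$, then $|u|^r\le e$, so $t\le T\ll|u|^{1-r/2}$.

By \eqref{eq:K} and the symmetry of the transition, it follows that $|K|\ll q(t)^{-2}$, where $q(t)=1+\min\{t,T-t\}$. For a Jacobi field, $E=|j|+q|j'|$ then satisfies $|E'|\ll E/q$ almost everywhere. Since $\int_0^Tdt/q\ll\log T$, Gronwall's inequality finishes the proof.
\end{proof}

\section{Poincar\'e section and first return map $f$}\label{sec:section}

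\subsection{Ideal triangles and rectangles}

Give $S_0$ an auxiliary hyperbolic metric with geodesic boundary. Cut it into hexagons by disjoint arcs, and spin the ends of the arcs around the necks in the positive direction \cite[\S3.9]{Th}. This divides the interior of $S_0$ into finitely many ideal triangles. Lift their sides, and replace each lift by the geodesic of $X$ with the same endpoints. We call these geodesics \emph{leaves}. Which leaves a geodesic crosses, and in what order, depends only on its endpoints. So this can be read off in the hyperbolic metric.

The vertices of the triangles are the points $B^+$. The leaves that end at $B^+$ form a \emph{fan} $(B^+,q_k)$, $k\in\Z$. The points $q_k$ move monotonically along the front arc of $B$, tending to $B^+$ as $k\to-\infty$ and to $B^-$ as $k\to+\infty$. The stabilizer of $B$ acts by shifting the index. Let $I_k$ be the closed subarc from $q_k$ to $q_{k+1}$, and put
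$$
J_k^-=\{B^+\}\cup\bigcup_{m\le k-2}I_m,\qquad
J_k^+=(\text{closure of the back arc})\cup\bigcup_{m\ge k+2}I_m .
$$

A geodesic that crosses two sides of a triangle cuts off their common vertex. We call this vertex its \emph{pivot} in that triangle.

\head{Rectangles} Two adjacent triangles form a quadrilateral. Choose two opposite sides of it, the \emph{entrance} and the \emph{exit}, and let $I,I'$ be the disjoint closed arcs of $\partial X$ behind them. The \emph{rectangle} $R=I\times I'$ is the set of oriented geodesics from $I$ to $I'$.

\medskip
There are finitely many rectangles modulo $\Gamma$. The geodesics in the interior of $R$ have different pivots in the two triangles, the \emph{past pivot} and the \emph{future pivot} of $R$. Conversely, every change of pivot corresponds to one rectangle. The rectangles with future pivot $B^+$, and those with past pivot $B^+$, are respectively
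$$
R_k^\pm=I_k\times J_k^\pm\qquad\text{and}\qquad \check R_m^\pm=J_m^\pm\times I_m\qquad(k,m\in\Z).
$$

\subsection{Construction of the section}

Given $R=I\times I'$, let $\delta_R$ be the sum of the signed distances to the entrance and to the exit. Each is counted positive on the side that faces $I'$.

\begin{lemma}\label{lem:section}
Along each geodesic of $R$, the function $\delta_R$ has positive derivative and exactly one zero. The zero lies in the closed quadrilateral.
\end{lemma}

\begin{proof}
Let $\delta$ be one of the two signed distances. If the geodesic crosses the corresponding side, then $|\delta|$ is convex with a single transverse zero, so $\delta'>0$. Otherwise the geodesic is backward asymptotic to the entrance, or forward asymptotic to the exit. Then $|\delta|$ is convex, positive, and tends to zero at that end, so again $\delta'>0$. Since $I\cap I'=\emptyset$, the sum runs from $-\infty$ to $+\infty$.

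At the zero the two signed distances have opposite signs, so the point lies between the entrance and the exit. No geodesic of $R$ crosses the other two sides.
\end{proof}

From now on we identify a geodesic of $R$ with its velocity at this zero. The quadrilateral is convex and lies in the interior of $\wt S_0$, so $\delta_R$ is smooth near it. Thus $R$ becomes a compact topological square in a smooth section, and its base points form a compact arc on which $K<0$. We use the coordinates $(x,\vartheta)$ of \eqref{eq:coord} on $R$. We choose $u_0$ so small that all base points lie outside the collars $\{0\le u\le u_0\}$.

\subsection{The first return map $f$}

Suppose that $z\in R_k^+$ and that $z^+$ is in the back arc of $B$. Its geodesic hits $B$ at some $(\theta,c)\in\R\times(-1,1)$. Continue with the geodesic that leaves $B$ into $\wt S_0$ at $(\theta+\zeta_0(c),c)$, and let $z^*$ be its forward endpoint. By Lemma~\ref{lem:twist}, the two pieces project to the same geodesic of $S$, before and after it crosses the cap.

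\head{Branches} For each boundary line $B$ we define the following \emph{branches} $w$, with domains $H_w$:
$$
\begin{array}{llll}
\text{direct:}&R_k^+\to\check R_m^-,&m\ge k+2,&H_w=\{z\in R_k^+:z^+\in I_m\};\\
\text{direct:}&R_k^-\to\check R_m^+,&m\le k-2,&H_w=\{z\in R_k^-:z^+\in I_m\};\\
\text{cap:}&R_k^+\to\check R_m^+,&m\in\Z,&H_w=\{z\in R_k^+:z^*\in I_m\}.
\end{array}
$$
The map $f_w$ sends $z$ to the same geodesic, or to its continuation, viewed in the target rectangle. Let $\tau_w$ be the flight time in $S$, and put $n_w=1+|m-k|$.

\medskip
Since $\wt S_0$ is convex, $f_w$ projects to a Poincar\'e map of $g_t$. We consider rectangles and branches modulo $\Gamma$. Reversing time exchanges $R_k^\pm$ with $\check R_k^\pm$, turns branches into inverse branches, and changes the sign of $Q$. So every statement below has a time-reversed version.

\begin{lemma}\label{lem:branch}
We have $z^*\to B^\pm$ as $z^+\to B^\pm$, uniformly on $R_k^+$. Each $H_w$ is compact, $f_w$ and $\tau_w$ are smooth near $H_w$, and $\tau_w>0$.
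\end{lemma}

\begin{proof}
Let $z^+\to B^+$. No geodesic from $I_k$ to $B^+$ meets $B$, so the hitting point satisfies $\theta\to+\infty$. Convexity of the distance to $B$ then gives $c\to1$. Since $\zeta_0$ is nondecreasing, the continuation starts from a point tending to $B^+$, and it makes an acute angle with $B$. Hence $z^*\to B^+$. The case of $B^-$ is the same. Compactness of $H_w$ follows. Smoothness follows from transversality and the proof of Lemma~\ref{lem:twist}.

For a cap branch, $\tau_w>0$ because the cap is crossed between the two rectangles. For a direct branch $R\to R'$, the forward half-plane of the entrance of $R'$ lies strictly inside that of the entrance of $R$. The same holds for the exits. Hence $\delta_{R'}<\delta_R$ everywhere, and $\tau_w>0$ by Lemma~\ref{lem:section}.
\end{proof}

\begin{lemma}\label{lem:return}
Almost every orbit of $g_t$ visits the rectangles, and the maps $f_w$ together form the first return map $f$. Any rectangle can be reached from any other by a sequence of branches.
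\end{lemma}

\begin{proof}
Discard the orbits that are asymptotic to a neck. They pass through the sets $\{|c|=1\}$, so they have measure zero. Any other orbit has a maximal segment in $S_0$. A lift of this segment crosses a bi-infinite sequence of triangles. Its pivot cannot be constant, since a geodesic that crosses arbitrarily far in the direction $k\to-\infty$ of a fan has $B^+$ as an endpoint. So the orbit visits a rectangle.

After a visit to $R_k^\pm$, the geodesic keeps the pivot $B^+$ until it heads for a side $(q_m,q_{m+1})$ or hits $B$. In the second case its continuation starts with pivot $B^+$ and keeps it until it heads for such a side. Thus the branches lead from each change of pivot to the next. As $\tau_w>0$, they list the visits in chronological order.

The map $f$ preserves a finite area. Each $H_w$ has nonempty interior; for cap branches this follows from Lemma~\ref{lem:branch} and the continuity of $z^*$. By Poincar\'e recurrence, reachability is therefore an equivalence relation. The list of branches shows that all rectangles with a pivot on a given neck are equivalent. A leaf between two necks gives a rectangle with one pivot on each, and the leaves connect all the necks.
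\end{proof}

\subsection{Hyperbolicity properties of $f$}

Let $\beta_w\ge\beta$ be the exponent of the neck to which the branch $w$ belongs.

\begin{lemma}[Growth and distortion]\label{lem:hyp}
The following hold uniformly over all branches $w$ and all $z,\bar z\in H_w$.
\begin{enumerate}[{\rm(1)}]
\item $\tau_w\approx n_w$ and $\|Df_w\|\approx n_w^{\beta_w+1}$. Also $\|Dg_t(z)\|\ll n_w^d$ for $0\le t\le\tau_w(z)$.
\item $Q(Df_wv)-Q(v)\gg|v|^2+|Df_wv|^2$. The four entries of $Df_w$ have the same sign and comparable size.
\item Between $z$ and $\bar z$, the time $\tau_w$ and the logarithms of the moduli of these entries change by $O(\Delta)$, where $\Delta=|z-\bar z|+|f_wz-f_w\bar z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first describe the branches with $n_w$ large. Using $\Gamma$, keep $k$ in a finite set. Then $H_w$ is close to one of the compact curves $I_k\times\{B^\pm\}$. This is clear for direct branches, and it follows from Lemma~\ref{lem:branch} and the continuity of $z^*$ for cap branches. The geodesics of such a curve cross the parallel $u=u_0$ of $B$ transversally, after a bounded time, with $|c|=1$. The same reasoning applies to $f_w(H_w)$ in backward time. Hence
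\begin{equation}\label{eq:factor}
f_w=P_{\rm out}\circ f_0\circ P_{\rm in}.
\end{equation}
Up to translations of $\theta\in\R$, the maps $P_{\rm in},P_{\rm out}$ belong to a finite family of Poincar\'e maps with bounded flight times. Each is a smooth diffeomorphism near a fixed compact set. The stabilizer of $B$ shifts $\theta$ and the index proportionally, so $|\zeta|\approx n_w$ on $H_w$. The signs of $c$ and $e$ are constant on $H_w$.

(1) For large $n_w$, use \eqref{eq:factor} and Lemma~\ref{lem:shear}. Only finitely many branches remain, and Lemma~\ref{lem:branch} covers them.

(2) By \eqref{eq:Q} and Lemma~\ref{lem:twist}, $Q$ does not decrease in $S_0$ or across a cap. The flight begins and ends with a segment of definite length on which $K$ is negative and bounded away from zero. Integrating \eqref{eq:Q} over these two segments gives the inequality.

So $Df_w$ maps the nonzero vectors of the closed positive quadrant into one component of $\{Q>0\}$, and its entries have the same sign. Taking $v$ to be a coordinate vector shows that the entries of each column are comparable. Taking $Df_wv$ to be a coordinate vector shows the same for the columns of the inverse, and hence for the rows of $Df_w$.

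(3) Again only large $n_w$ needs an argument. Since $\zeta$ is the difference between the exit and entry values of $\theta$, up to a constant, we have $|\zeta(c)-\zeta(\bar c)|\ll\Delta$. By Lemma~\ref{lem:shear}(1), both $T$ and $\log|\zeta'|$ have bounded derivative with respect to $\zeta$. So they change by $O(\Delta)$. The derivatives and flight times of $P_{\rm in}$ and $P_{\rm out}$ are Lipschitz functions of $z$ and of $f_wz$, respectively. Thus $\tau_w$ changes by $O(\Delta)$ and $Df_w$ changes by $O(\Delta\|Df_w\|)$. Now apply (1) and (2).
\end{proof}

\head{$u$-curves and $s$-curves} An arc in a rectangle is a \emph{$u$-curve} if $x$ and $\vartheta$ are weakly monotone along it in the same sense. It is an \emph{$s$-curve} if they are weakly monotone in opposite senses. A $u$-curve in $I\times I'$ is \emph{full} if $z^+$ maps it onto $I'$, and an $s$-curve is \emph{full} if $z^-$ maps it onto $I$.

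\medskip
These curves are rectifiable, with uniformly bounded length, and full curves have length $\approx1$. By Lemma~\ref{lem:hyp}(2), $f_w$ maps $u$-curves in $H_w$ to $u$-curves.

Apply the Gauss--Bonnet formula to the region between two asymptotic rays. Since $K<0$ at the base points, $\vartheta$ is a strictly decreasing function of $x$ on each level set of $z^+$. Similarly, it is strictly increasing on each level set of $z^-$. So the level sets of $z^-$ are full $u$-curves, and $z^+$ is injective on every $u$-curve. A full $u$-curve is thus a graph over $I'$. It meets every full $s$-curve, since that is a graph over $I$.

\begin{lemma}[Markov property]\label{lem:Markov}
Let $w$ be a branch from $R$, and let $W\subset R$ be a full $u$-curve. Then $W\cap H_w$ is an arc, and $f_w$ maps it onto a full $u$-curve. The arcs for different branches meet at most in endpoints.
\end{lemma}

\begin{proof}
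For direct branches this holds because $z^+$ is strictly monotone on $W$. For cap branches, consider the open subarc of $W$ on which $z^+$ lies in the back arc. Its geodesics reach $B$ with $Q=\delta\theta\,\delta c>0$. So $\theta$ and $c$ are monotone in the same sense, and so are $\theta+\zeta_0(c)$ and $c$. Two distinct rays that leave $B$ with $(\theta-\bar\theta)(c-\bar c)\ge0$ cannot be asymptotic, again by Gauss--Bonnet. Hence $z^*$ is strictly monotone on the subarc. By Lemma~\ref{lem:branch} it covers the whole front arc, and so it covers each $I_m$ exactly once.
\end{proof}

\section{The geodesic flow is a Gibbs--Markov flow}\label{sec:verify}

A \emph{word} $w=w_1\dots w_n$ is a sequence of composable branches. Let $f_w$ be the composition, $H_w$ its domain, and $\tau_w$ the total flight time. Lemma~\ref{lem:Markov} extends to words by induction. Define $p_w=1/\max_{H_w}\|Df_w\|$.

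\begin{lemma}\label{lem:words}
Let $w$ be a word of $n$ branches.
\begin{enumerate}[{\rm(1)}]
\item Any two points of $H_w$ are joined by a path in $H_w$ whose image after $i$ branches has length $\ll\lambda^i+\lambda^{n-i}$, for all $0\le i\le n$.
\item On $H_w$ all entries of $Df_w$ have modulus $\approx1/p_w$. Moreover $p_w\ll\lambda^n$ and $p_{ww'}\approx p_wp_{w'}$.
\item If $W$ is a full $u$-curve in the first rectangle, then $W\cap H_w$ has length $\approx p_w$. The area of $H_w$ is $\ll p_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(v)\ge0$. By Lemma~\ref{lem:hyp}(2), the first branch makes $Q\gg|v|^2$, and each later branch multiplies $Q$ by at least a fixed factor greater than one. Hence $|Df_wv|\gg\lambda^{-n}|v|$.

(1) Let $W$ be a full $u$-curve through $z$, and let $W'$ be a full $s$-curve through $f_w\bar z$. Then $f_w(W\cap H_w)$ meets $W'$ at a point $f_wz'$. Go from $z$ to $z'$ along $W$, and from $z'$ to $\bar z$ along $f_w^{-1}W'$. Both arcs lie in $H_w$, by Lemma~\ref{lem:Markov} and its reversal. All their images have bounded length. The first arc is expanded exponentially in forward time, and the second in backward time.

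(2) Up to sign, $Df_w$ is a product of positive matrices. By (1) and Lemma~\ref{lem:hyp}(3), each entry of the product varies by a bounded factor on $H_w$. The four entries are comparable because this is so for the first and the last factor. The remaining claims follow.

(3) The length estimate follows from (2) and Lemma~\ref{lem:Markov}. Fix a full $s$-curve contained in $H_w$. Each point of $H_w$ is joined to it by a $u$-curve in $H_w$ of length $\ll p_w$. So $H_w$ lies within $O(p_w)$ of a curve of bounded length.
\end{proof}

\head{The alphabet $\A$} Fix a rectangle $R_0$ whose future pivot is on a neck of order $r$. Let $\A$ be the set of \emph{loops}: words from $R_0$ to $R_0$ with no intermediate visit to $R_0$.

\begin{lemma}[Tails]\label{lem:tails}
The sum of $p_w$ over the words of $n$ branches, none of which ends in $R_0$, is $O(\lambda^n)$. For $t\ge1$, the sum of $p_\sa$ over the loops with $\max\tau_\sa>t$ is $\approx t^{-\beta}$.
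\end{lemma}

\begin{proof}
Take a full $u$-curve $W$ in any rectangle, and let $E_n$ be the union of the arcs $W\cap H_w$ over the words in the first statement. By Lemma~\ref{lem:return}, each such word can be continued to $R_0$ by a word from a fixed finite list, of length at most $n_0$ say. By Lemma~\ref{lem:words}, the continuation occupies a definite fraction of $W\cap H_w$. So the length of $E_n$ decreases by a definite factor every $n_0$ steps. This proves the first statement.

For single branches, Lemma~\ref{lem:hyp}(1) gives
$$
\sum_{\max\tau_w>t}p_w\ll t^{-\beta}\qquad(t>0),
$$
since each value of $n_w$ occurs a bounded number of times. A loop with $n$ branches and time greater than $t$ has a branch with time greater than $t/n$. Split the loop at that branch, and apply the first statement to the parts before and after it. The sum in the second statement is therefore
$$
\ll\sum_{n\ge1}n\lambda^n(t/n)^{-\beta}\ll t^{-\beta}.
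$$
Conversely, each branch $w$ from $R_0$ begins a loop $\sa$ with $p_\sa\approx p_w\approx n_w^{-\beta-1}$ and $\tau_\sa\gg n_w$. All large values of $n_w$ occur, which gives the lower bound.
\end{proof}

\head{The coding} Let $y\in Y=\A^\Z$. By Lemmas~\ref{lem:Markov} and~\ref{lem:words},
$$
W^s(y)=\bigcap_nH_{y_0\dots y_n}
$$
is a limit of full $s$-curves and meets each level set of $z^-$ once. So it is a full $s$-curve. In the same way the past of $y$ defines a full $u$-curve $W^u(y)$. By Lemma~\ref{lem:words}(1) the two curves meet in a single point $\pi y$. Put $\tau(y)=\tau_{y_0}(\pi y)$, so that $g_{\tau(y)}\pi y=\pi Fy$ in $M$.

By Lemmas~\ref{lem:return}, \ref{lem:words}(3) and~\ref{lem:tails}, almost every orbit visits $R_0$. By recurrence it does so infinitely often in both time directions. Let $\nu$ be the law of the itinerary of a point of $R_0$ chosen according to normalized area. Then $\nu$ is $F$-invariant, and $(g_t,\mu)$ is isomorphic to the suspension of $(F,\nu)$ with roof $\tau$.

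\begin{proposition}\label{prop:Gibbs}
The measure $\nu$ is a Gibbs measure, with $\nu[y_0\dots y_{n-1}]\approx p_{y_0\dots y_{n-1}}$. The roof $\tau$ is locally H\"older, $\inf\tau>0$, and $\nu(\tau>t)\approx t^{-\beta}$ for $t\ge1$. If $y_0=\bar y_0$, then
\begin{equation}\label{eq:shadow}
\operatorname{dist}(g_t\pi y,g_t\pi\bar y)\ll\tau(y)^d\lambda^{N(y,\bar y)}\quad\text{for }0\le t\le\tau(y).
\end{equation}
\end{proposition}

\begin{proof}
Let $N=N(y,\bar y)\ge1$, and suppose that the loop $y_0$ has $n$ branches. Apply Lemma~\ref{lem:words}(1) to the word $y_{-N+1}\dots y_{N-1}$. At the $i$th rectangle of $y_0$, the two orbits are joined by a path of length $\ll\lambda^N(\lambda^i+\lambda^{n-i})$. These lengths sum to $O(\lambda^N)$.

By Lemma~\ref{lem:hyp}(3), $\tau$ is therefore locally H\"older. So are the logarithms of the entries of the positive matrix $\mathcal A(y)=\pm Df_{y_0}(\pi y)$. Also, the two orbits reach each rectangle with a time lag $O(\lambda^N)$. Integrating the bound on $Dg_t$ from Lemma~\ref{lem:hyp}(1) along the paths gives \eqref{eq:shadow}. Here we use that $\tau_w$ varies by $O(1)$ on $H_w$ and that the flow is Lipschitz over bounded times.

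The matrices $\mathcal A(y)$ have uniformly comparable entries, so they contract the Hilbert metric of the positive quadrant uniformly. Hence the cones $\mathcal A(F^{-1}y)\cdots\mathcal A(F^{-n}y)\R_+^2$ shrink to a ray, whose unit vector $v(y)$ is H\"older in $y$. The function $U(y)=\log|\mathcal A(y)v(y)|$ is locally H\"older, and $e^{-U_n(y)}\approx p_{y_0\dots y_{n-1}}$. By Sinai's lemma we may replace $U$ by a one-sided function with the same two properties.

Summing lengths along one full $u$-curve gives $\sum p_{y_0\dots y_{n-1}}\ll1$, uniformly in $n$. So $U$ has a Gibbs measure $\nu'$, and $P\le0$. By Lemma~\ref{lem:words}(3),
$$
\nu[y_0\dots y_{n-1}]\ll p_{y_0\dots y_{n-1}}\approx e^{nP}\nu'[y_0\dots y_{n-1}].
$$
Summing over cylinders shows that $P=0$. Then $\nu$ is absolutely continuous with respect to the ergodic measure $\nu'$, so $\nu=\nu'$. The tail estimate now follows from Lemma~\ref{lem:tails}.
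\end{proof}

\head{The roof $\varphi$} Put $\chi=\chi_\tau$ and $\varphi=\tau+\chi\circ F-\chi$. This function is one-sided and locally H\"older, and $|\varphi_n-\tau_n|\le2\|\chi\|_\infty$ for all $n$.

\begin{lemma}\label{lem:eigen}
There is a finite set $\A_0$ on which $\varphi$ has no approximate eigenfunctions. For every $k\ge1$, the same holds for the roof $\varphi_k$ over $F^k$ and the set $\A_0^k$.
\end{lemma}

\begin{proof}
Take two pasts and two futures, and let $y^{ij}\in Y$ have the $i$th past and the $j$th future. Put
$$
D_n=\sum_{i,j\in\{1,2\}}(-1)^{i+j}\varphi_n(F^{-n}y^{ij}).
$$
Since $\varphi$ is one-sided and locally H\"older, $D_n=D+O(\lambda^n)$ for some number $D$, uniformly in the four sequences.

We compute $D$ from \eqref{eq:contact}. Suppose that $y,\bar y$ have the same future, and let $\gamma$ be the arc of $W^s(y)$ from $\pi y$ to $\pi\bar y$. Its forward images shrink, so \eqref{eq:Sinai} gives $\chi(\bar y)-\chi(y)=-\int_\gamma\alpha$. If instead they have the same past and $\gamma\subset W^u(y)$, then
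$$
\varphi_n(F^{-n}\bar y)-\varphi_n(F^{-n}y)\longrightarrow\int_\gamma\alpha+\chi(\bar y)-\chi(y).
$$
So $\pm D$ is the integral of $\alpha$ around the quadrilateral with corners $\pi y^{ij}$ and with stable and unstable sides. When this is a Jordan curve, $|D|$ is the enclosed area.

The sets $H_\sa$, $\sa\in\A$, are nonoverlapping bands across $R_0$. Choose $\sa_1,\sa_2,\sa_3$ so that $H_{\sa_2}$ lies between $H_{\sa_1}$ and $H_{\sa_3}$. Choose $\sfb_1,\sfb_2,\sfb_3$ in the same way for the bands $f_\sfb(H_\sfb)$. Let $\A_0$ consist of these symbols. Use the constant pasts $\dots\sfb_1\sfb_1$ and $\dots\sfb_3\sfb_3$, and the futures $\sa_1^\infty$ and $\sa_1^m\sa_3\sa_1^\infty$.

The resulting quadrilateral is a Jordan curve in $H_{\sa_1^m}$, and it encloses $H_{\sa_1^m\sa_2}\cap f_{\sfb_2}(H_{\sfb_2})$. By Proposition~\ref{prop:Gibbs}, $|D|\approx p_{\sa_1^m}$. These numbers tend to zero, and consecutive ones are comparable. So there is $c_0>0$ such that, for every large $|b|$, some $m$ gives $c_0\le|bD|\le1$.

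Now suppose that \eqref{eq:approx} holds, and evaluate it at the four points $F^{-n}y^{ij}$. In the alternating product, the factors $e^{i\omega}$ and $h(y^{ij})$ cancel. The values of $h$ at $F^{-n}y^{i1}$ and $F^{-n}y^{i2}$ differ by $O(|b|\lambda^n)$. Therefore
$$
|e^{ibD}-1|\ll|b|^{-\kappa_2}+|b|\lambda^n .
$$
For large $\kappa_1$ the right side tends to zero, which is a contradiction. For $F^k$, use $kn$ in place of $n$.
\end{proof}

\section{Proof of the theorems and statistical limit laws}\label{sec:proofs}

Let $\phi$ be $\eta$-H\"older. Interpolating between \eqref{eq:shadow} and the trivial bound, we get for every small $\epsilon>0$ a constant $\lambda<1$ such that
\begin{equation}\label{eq:obs}
|\phi(g_t\pi y)-\phi(g_t\pi\bar y)|\ll\|\phi\|_{C^\eta}\,\tau(y)^\epsilon\lambda^{N(y,\bar y)}\quad\text{for }0\le t\le\tau(y).
\end{equation}
The estimate survives a bounded enlargement of the time interval.

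\subsection{Upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:caps}(1)]
Choose $k$ so large that $\varphi_k\ge1$, and regard $F^k$ as the shift with alphabet $\A^k$. The formula
$$
\Pi(y,u)=g_{u+\chi(y)}\pi y
$$
defines a measure-preserving semiconjugacy from the suspension of $F^k$ with roof $\varphi_k$ to $(g_t,\mu)$. By Proposition~\ref{prop:Gibbs} and Lemma~\ref{lem:eigen}, this suspension satisfies the hypotheses of Theorem~\ref{thm:BBM}.

Apply \eqref{eq:obs} to each of the $k$ loops in a symbol, and recall that $\tau$ and $\chi$ are locally H\"older. It follows that the lift by $\Pi$ of every $\eta$-H\"older function is admissible. The lift is also H\"older in $u$, and lifting commutes with $\partial_t$. Theorem~\ref{thm:BBM} gives the rate $t^{-(\beta-1)}=t^{-a}$.
\end{proof}

\subsection{Optimality of the exponent}\label{ss:lower}

Say that a Banach space valued function of small $s>0$ \emph{has a $q$-expansion} if it equals a polynomial up to $O(s^q)$. Call it \emph{regular} if this holds for every $q<\beta$. Both properties are preserved by sums, products and analytic maps.

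\begin{proof}[Proof of Theorem~\ref{thm:caps}(2)]
Take a small embedded flow box over a disc in the interior of $R_0$, of length less than $\inf\tau$ and away from the necks. On it put $\phi(g_uz)=h_1(z)h_2(u)$, where $h_1,h_2$ are nonzero, nonnegative smooth bump functions. Put $\phi=0$ elsewhere. We write $h_1$ also for $h_1\circ\pi$, and $\bar\tau=\int\tau\,d\nu$.

\head{Step 1 (Renewal formula)} Let $\widehat C(s)$ be the Laplace transform of $\int\phi\,(\phi\circ g_t)\,d\mu$. Summing over the returns to $R_0$, we find that $\widehat C(s)$ equals an entire function plus
\begin{equation}\label{eq:renewal}
\bar\tau^{-1}\widehat h_2(s)\widehat h_2(-s)\sum_{n\ge0}\int v_s\,(w_s\circ F^n)\,e^{-s\varphi_n}\,d\nu,
\end{equation}
where $v_s=h_1e^{-s\chi}$ and $w_s=h_1e^{s\chi}$.

Freeze the distant past coordinates and telescope. This gives $w_s=\sum_{k\ge0}w_{s,k}$, where $w_{s,k}$ depends only on the coordinates $\ge-k$, is analytic in $s$, and is $O(\lambda^k)$ for $|s|\le1$. The functions $\varphi_n$ are uniformly bounded below, and $\|\varphi_n\|_q\ll n$ for $q<\beta$. By Taylor's formula, the terms with $n<k$ therefore add up to a regular function. For the same reason,
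$$
W(s)=\sum_{k\ge0}e^{-s\varphi_k}\,w_{s,k}\circ F^k
$$
is regular with values in $L^1$.

In the terms with $n\ge k$, we may replace $v_s$ by its conditional expectation $\bar v_s$ on the future. This is an analytic family of Lipschitz functions. With $\cL_sv=\cL(e^{-s\varphi}v)$, these terms add up to $\sum_{n\ge0}\int W(s)\,\cL_s^n\bar v_s\,d\nu$.

The family $\cL_s$ is regular in the operator norm on Lipschitz functions. Indeed, the part of $\cL$ that comes from the symbol $\sa$ has norm $O(\nu[\sa])$, and the Lipschitz constant of $\varphi$ on $[\sa]$ is bounded. So Taylor's formula can be applied on each $[\sa]$ and summed. By the spectral gap, $\cL_s$ has a regular leading eigenvalue $\Lambda(s)=1-\bar\tau s+o(s)$, with a regular spectral projection. The rest of its spectrum stays uniformly inside the unit disc. Consequently
\begin{equation}\label{eq:pole}
\widehat C(s)=G_0(s)+\frac{G_1(s)}{1-\Lambda(s)},
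\end{equation}
where $G_0,G_1$ are regular and $G_1(0)=\bar\tau^{-1}\bigl(\int h_1\,d\nu\int h_2\,du\bigr)^2>0$.

\head{Step 2 (Comparison with the tail)} Suppose that $\rho_{\phi,\phi}(t)=O(t^{-a-\epsilon})$. We may assume that $\epsilon<1$ and $\beta+\epsilon\notin\Z$. Then $\widehat\rho_{\phi,\phi}$ has an $(a+\epsilon-1)$-expansion. So
$$
s\widehat C(s)=\Bigl(\int\phi\,d\mu\Bigr)^2+s\widehat\rho_{\phi,\phi}(s)
$$
has a $(\beta+\epsilon-1)$-expansion. By \eqref{eq:pole} the same is true of $s/(1-\Lambda(s))$, whose limit at $0$ is nonzero. Hence $\Lambda$ has a $(\beta+\epsilon)$-expansion.

Let $\psi_s$ be the leading eigenfunction with integral one. It is regular, $\psi_0=1$, and
$$
\Lambda(s)=\int e^{-s\varphi}\,d\nu+\int(e^{-s\varphi}-1)(\psi_s-1)\,d\nu .
$$
The last integrand is a product of two regular functions that vanish at $0$. So it has a $q$-expansion for every $q<\beta+1$. Thus $\int e^{-s\varphi}d\nu$ has a $(\beta+\epsilon)$-expansion.

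A finite difference of even order $k>\beta+\epsilon$ kills the polynomial part, and gives
$$
\int(1-e^{-s\varphi})^k\,d\nu\ll s^{\beta+\epsilon}.
$$
Hence $\nu(\varphi>1/s)\ll s^{\beta+\epsilon}$, which contradicts Proposition~\ref{prop:Gibbs}.
\end{proof}

\subsection{Statistical limit laws}

\begin{proof}[Proof of Theorem~\ref{thm:caps}(3)]
Let $\Phi(y)=\int_0^{\tau(y)}\phi(g_t\pi y)\,dt$, which has mean zero. Since $\beta>2$, we can choose $\epsilon$ in \eqref{eq:obs} so that $\tau^{1+\epsilon}\in L^2$. Then $\Phi\in L^2$ and
$$
\|\Phi-\mathbb E(\Phi\mid y_{-n},\dots,y_n)\|_2\ll\|\phi\|_{C^\eta}\lambda^n .
$$
Let $\mathcal F$ be the $\sigma$-algebra of the future. By this estimate and $\psi$-mixing, both $\|\mathbb E(\Phi\circ F^{-n}\mid\mathcal F)\|_2$ and $\|\Phi\circ F^n-\mathbb E(\Phi\circ F^n\mid\mathcal F)\|_2$ are summable over $n\ge0$. Gordin's argument \cite{Go} gives
$$
\Phi=\Phi'+\chi'\circ F-\chi',
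$$
where $\Phi',\chi'\in L^2$ and the functions $\Phi'\circ F^n$ are reverse martingale differences. So $\Phi$ satisfies the weak invariance principle with variance $\|\Phi'\|_2^2$.

Since $\tau\in L^2$, we have $\max_{i\le n}\tau\circ F^i=o(n^{1/2})$ almost surely. Under this condition the invariance principle passes to the bounded observable $\phi$ of the suspension flow, with variance $\|\Phi'\|_2^2/\bar\tau$; see \cite{MZ} and \cite[Section~6]{KM}.

The map $\phi\mapsto\Phi'$ is linear and bounded, so the variance vanishes on a closed subspace. To see that this subspace is proper, take the observable of Section~\ref{ss:lower} minus its mean. The corresponding $\Phi$ is a combination of $h_1$ and a nonzero multiple of $\tau$, so it is locally H\"older and unbounded. After adding a bounded coboundary we may assume that it is one-sided. Then $\cL\Phi$ is Lipschitz, and $\chi'=\sum_{n\ge1}\cL^n\Phi$ is bounded by the spectral gap. Hence $\Phi'\ne0$.
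\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the smooth metric of Lemma~\ref{lem:exist} with $r=3$, so that $a=5$. Part (1) of Theorem~\ref{thm:caps} with $\eta=1$ gives the bound, with $k=k_0+1$. Parts (2) and (3) give the remaining statements.
\end{proof}

\end{document}
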